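\documentclass[12pt,a4paper,leqno]{article}

\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\One}{\mathbf1}
\newcommand{\ot}{\otimes}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\renewcommand{\phi}{\varphi}
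\newcommand{\ip}[2]{\langle#1,#2\rangle}

\begin{document}

\title{Irreducible Continuous Products of Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every nontrivial compact metrizable group with trivial center acts on a
product system so that its currents are irreducible. This is impossible in
Fock space: the product system must be of type $III$. A continuum of such
systems is constructed, over the line and over $\R^d$, and the Kazhdan groups
that admit an irreducible continuous product of representations are determined.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

One of the first tasks set for continuous tensor products of Hilbert spaces
\cite{AW} was to multiply together a continuum of representations of a group
$G$, one for each point of a space $X$. The aim was an irreducible
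representation of the group of currents, that is, of maps $X\to G$. The
classical solution \cite{St,Ara,PS} exponentiates a $1$-cocycle of $G$ in a Fock
space. Vershik, Gelfand and Graev \cite{VGG1,VGG2} showed that the outcome can be
irreducible, notably for $SO(n,1)$ and $SU(n,1)$. However, the cocycle must not
be a coboundary. By Delorme's theorem \cite{De}, this excludes every group with
Kazhdan's property (T), and in particular every compact group.

For compact Lie groups there are two well-known substitutes. The energy
representation \cite{Is,GGV,AH} lives in a Fock space, but it uses the derivative
of the current and does not represent step functions. Positive energy
representations of loop groups attach to an interval a factor of type $III_1$
\cite{Wa}, and so they do not split the Hilbert space into a tensor product.

Continuous products that are not Fock spaces were found by Powers \cite{Po} and
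by Tsirelson and Vershik \cite{TV}. Tsirelson \cite{Ts} constructed a continuum
of product systems of type $III$, that is, without decomposable vectors. Further
families appear in \cite{BS,IS1,IS2,Fl}. As far as we know, none of them has
added a group to the classical list.\footnote{The Weyl operators of the
off-white noises of \cite{Ts} may be read as currents of the Heisenberg group.
That group has cocycles, and Fock space already serves it.} We show that type
$III$ does add groups, and we find all the Kazhdan groups that it adds.

\medskip

Main results: Let $G$ be a nontrivial compact metrizable group with trivial
center. In every dimension $d$, the step currents of $G$ act irreducibly on a
continuous product of Hilbert spaces over $\R^d$, covariantly under all
motions. If $G$ is a connected Lie group, the smooth currents act irreducibly
too. There is a continuum of mutually non-isomorphic products of this kind, all
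of type $III$ (Theorem \ref{main}). A Kazhdan group acts irreducibly on some
product system if and only if it maps densely into a nontrivial compact
metrizable group with trivial center, and the product system is then necessarily
of type $III$ (Theorem \ref{criterion}). Thus the answer is positive for $SO(3)$,
the symmetric group $S_3$ and $SL_3(\Z)$, and negative for $SL_3(\R)$. No
criterion is claimed for groups without property (T).

\medskip

Main ingredients: two operations on a Fock space, flooding and splitting
(Sect.~3), which transfer the positions of particles into the spins of other
particles (Sect.~4); and an inductive limit along isometries that respect the
tensor product only approximately (Sect.~5). Reaching type $III$ through
infinitely many stages has a precedent in the infinite products suggested by
Liebscher \cite[Note 4.4]{Li} and constructed by Floricel \cite{Fl}. Sect.~4
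uses a principle of quantum error correction: information can be recovered when
the environment learns nothing about it \cite{KL}. The invariant of Sect.~7 is
modeled on the sequences of elementary sets used in \cite{Ts}.

\section{Basic notions}

It helps to see first what goes wrong in a Fock space. Take $G=SO(3)$. A state
is a superposition of finite configurations of particles, each carrying a vector
of $V=\C^3$. A current turns the particles but cannot move them. Functions of
the positions therefore commute with all currents.

Now $V\ot V$ contains both $\C$ and $V$. So a particle can be disguised as a
tight pair of particles, and placed in a dense gas of pairs that are in the
invariant state. The positions of the pairs then say almost nothing about the
original particle. To move it, we need only change which pair is the exceptional
one, and linear combinations of currents can do this. The positions of the pairs
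still commute with the currents, but they can be disguised in turn. After
infinitely many steps nothing is left to commute.

\begin{quote}
All Hilbert spaces below are complex and separable. All representations of
groups are unitary and strongly continuous.
\end{quote}

Let $X$ be either $\R^d$ or the torus $\R^d/(2\Z)^d$, $d\ge1$. A \emph{motion} is
an isometry of $X$. We write $|A|$ for the Lebesgue measure of $A\subset X$, and
$A_{+w}$ for its closed $w$-neighborhood. We put $Q=(0,1]^d$; dyadic cubes are
half-open in the same way.

\begin{definition}
A \emph{domain} is a bounded Borel set $A\subset X$ such that
$|(\pd A)_{+w}|=O(w^\kappa)$ as $w\to0$, for some $\kappa>0$.
\end{definition}

Boxes and balls are domains, and so are finite unions, intersections and
differences of domains.

\begin{definition}
(a) A \emph{continuous product} over $X$ consists of nonzero Hilbert spaces
$H_A$, one for each domain $A$, and unitary operators
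$W_{A,B}:H_A\ot H_B\to H_{A\cup B}$ for disjoint $A,B$. The resulting
identification of $H_{A_1}\ot\dots\ot H_{A_k}$ with $H_{A_1\cup\dots\cup A_k}$
must not depend on the order or the bracketing. An \emph{isomorphism} is a
family of unitary operators $H_A\to H'_A$ compatible with $W$.

(b) The product is \emph{homogeneous} if every motion $u$ acts by unitary
operators $\theta^u:H_A\to H_{uA}$, compatibly with $W$ and with composition.

(c) The product is \emph{of type $III$} if $H_Q$ contains no nonzero vector that
is a product vector for every partition of $Q$ into two domains.
\end{definition}

\begin{definition}
An \emph{action} of a topological group $G$ on a continuous product is a family
of representations $\pi_A$ of $G$ on $H_A$, compatible with $W$ (and with
$\theta$, in the homogeneous case). A \emph{step current} on $A$ is a map
$g:A\to G$ that takes constant values $g_1,\dots,g_k$ on domains
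$A_1,\dots,A_k$ partitioning $A$. It acts on $H_A$ by
\[
\pi(g)=\pi_{A_1}(g_1)\ot\dots\ot\pi_{A_k}(g_k)\,.
\]
The action is \emph{irreducible} if the step currents act irreducibly on every
$H_A$.
\end{definition}

A step current on $Q$ is \emph{of mesh $r$}, where $r$ is a power of $1/2$, if it
is constant on each dyadic cube of side $r$. It is \emph{dyadic} if this holds
for some $r$.

\begin{remark}\label{oneQ}
The von Neumann algebras $\A_A$ generated by step currents satisfy
$\A_{A\cup B}=\A_A\ot\A_B$. Hence irreducibility holds on $A\cup B$ if and only
if it holds on both $A$ and $B$. In the homogeneous case it is therefore enough
to check it on $Q$.
\end{remark}

For $X=\R$ we also use Arveson's language \cite[Chap.~3]{Ar}. A \emph{product
system} is a Borel family of infinite-dimensional Hilbert spaces $\cE_t$, $t>0$,
with an associative Borel multiplication identifying $\cE_s\ot\cE_t$ with
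$\cE_{s+t}$. A \emph{unit} is a nonzero multiplicative Borel section, and
\emph{type $III$} means that there is no unit. An \emph{action} of $G$ is a
homomorphism into the automorphism group of $\cE$ whose restriction $\pi_t$ to
each $\cE_t$ is strongly continuous. Step currents are now the operators
$\pi_{t_1}(g_1)\ot\dots\ot\pi_{t_k}(g_k)$, $t_1+\dots+t_k=1$. The action is
\emph{irreducible} if they act irreducibly on $\cE_1$.

We shall represent more currents than step currents. A compact metrizable group
$G$ has a bi-invariant metric of diameter at most $1$ in which every
finite-dimensional representation is a Lipschitz map. For instance, take
$\sum_{j\ge1}2^{-j-1}\|U_j(g)-U_j(h)\|$, where $U_j$ runs over the irreducible
representations. We fix such a metric. For a connected Lie group we take it to
be Riemannian.

\begin{definition}
A measurable map $g:A\to G$ is a \emph{regular current} if the function
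\[
\vartheta_g(w)=\sup_{|y|\le w}\int_{A\cap(A-y)}\dist\bigl(g(x+y),g(x)\bigr)\,dx
\]
satisfies $\vartheta_g(w)\le cw^\kappa$ for $0<w<1$, with some constants
$c,\kappa>0$.
\end{definition}

Regular currents form a group. It contains all step currents and all H\"older
continuous currents.

\section{What irreducibility forces}

We use three facts about a second countable locally compact group $G$, taken
from \cite[Prop.~A.1.12, Th.~C.5.6, Th.~2.12.4]{BHV}.

(F1) If a tensor product of two representations has a nonzero invariant vector,
then each of them has a nonzero finite-dimensional subrepresentation.

(F2) If a sequence of normalized continuous positive definite functions tends to
$1$ pointwise, then it tends to $1$ uniformly on compact sets. (This is Raikov's
theorem combined with dominated convergence.)

(F3) If $G$ has property (T), then every continuous isometric action of $G$ on a
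Hilbert space has a fixed point.

\begin{theorem}\label{necessary}
Let a second countable locally compact group $G$ with property (T) act
irreducibly on a product system $\cE$. Then

(a) the strong closure $L$ of $\pi_1(G)$ is a nontrivial compact metrizable group
with trivial center;

(b) $\cE$ is of type $III$.
\end{theorem}

\begin{proof}
(a) The system $\cE$ comes from an $E_0$-semigroup on some $\mathcal B(H)$, so
that $H=\cE_t\ot H$ for all $t$. Each automorphism of $\cE$ gives a strongly
continuous cocycle \cite[Sect.~3.8, 4.10]{Ar}. Thus $\pi_t(g)\ot\One\to\One$
strongly as $t\to0$, for each $g$. By (F2) and property (T), $\pi_t$ has a
nonzero invariant vector for all small $t$. Taking tensor powers, we get one for
every $t$.

Let $\cE_t^c\ne0$ be the closed span of the finite-dimensional invariant
subspaces of $\cE_t$. If a representation has no finite-dimensional
subrepresentation, then by (F1) neither does its tensor product with any other
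representation. Therefore
\[
\cE_1^c=\cE_{t_1}^c\ot\dots\ot\cE_{t_k}^c
\quad\text{whenever } t_1+\dots+t_k=1\,.
\]
So $\cE_1^c$ is invariant under step currents, and $\cE_1^c=\cE_1$. It follows
that $\pi_t$ is a direct sum of finite-dimensional representations for every
$t\le1$. The closure of $\pi_t(G)$ is then a compact metrizable group. If $L$
were trivial, all step currents would be scalars, which is excluded.

Let $z$ be central in $L$, and let $t_1+\dots+t_k=1$. By compactness,
$z=z_1\ot\dots\ot z_k$ with $z_i$ in the closure of $\pi_{t_i}(G)$. Since $z$
commutes with $\pi_1(g)$, the group commutator of $z_i$ and $\pi_{t_i}(g)$ is a
scalar. It fixes the invariant vectors of $\cE_{t_i}$, so it equals $\One$.
Hence $z$ commutes with all step currents and is a scalar. It fixes an invariant
vector, so $z=\One$.

(b) Suppose that there is a unit. The subsystem generated by the units is a Fock
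system, possibly one-dimensional \cite[Chap.~6]{Ar}. Hence the normalized units,
taken up to factors $e^{i\lambda t}$, are the points of a Hilbert space, with
distance given by
\[
|\ip{u_1}{u'_1}|^2=\exp\bigl(-\dist^2(u,u')\bigr)\,.
\]
The group $G$ acts on this space continuously and isometrically. By (F3) there
is a unit $u$ such that $\pi_t(g)u_t\in\C u_t$ for all $t$ and $g$. The line
$\C u_1$ is then invariant under step currents, a contradiction.
\end{proof}

Part (b) is the classical obstruction. We now show that the condition in (a) is
also sufficient.

\section{Flooding and splitting}

\begin{quote}
In Sections 3--7, $G$ is a nontrivial compact metrizable group with trivial
center. The letters $K,M,U,V$ denote finite-dimensional representations of $G$,
and $K(g)$ is the operator of $g$ on $K$. The trivial representation is $\C$.
\end{quote}

We fix a nontrivial irreducible representation $V$ and an element $g_0\in G$ with
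$V(g_0)\ne\One$. The following lemma is the only place where the center
matters.\footnote{It is a form of the description of the center by the chain
group, see \cite{Mu}.}

\begin{lemma}\label{molecule}
Let $K$ be any finite-dimensional representation, and $U$ a nontrivial
irreducible one. There exist $p\ge3$ and nontrivial irreducible representations
$V_1=V$, $V_2=U$, $V_3,\dots,V_p$ such that $M=V_1\ot\dots\ot V_p$ contains
$K\oplus\C$.
\end{lemma}

\begin{proof}
Call a representation neutral if it is a tensor product of representations
$U'\ot\overline{U'}$ with $U'$ nontrivial and irreducible. Every neutral
representation contains $\C$. The matrix coefficients of the neutral
representations span a self-adjoint unital algebra of functions on $G$. This
algebra separates points, because an element acting trivially on every
$U'\ot\overline{U'}$ is scalar in every irreducible representation, hence
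central. By the Stone--Weierstrass theorem and Schur orthogonality, every
irreducible representation occurs in a neutral one.

So $U'\oplus\C$ lies in a neutral representation for each nontrivial irreducible
$U'$. The same holds for $\C\oplus\C$, which is contained in
$(U'\oplus\C)\ot(\overline{U'}\oplus\C)$. Since
$(K'\oplus\C)\ot(K''\oplus\C)$ contains $K'\oplus K''\oplus\C$, some neutral
representation contains $K\oplus\C$. Multiply it by
$V\ot U\ot\overline V\ot\overline U$.
\end{proof}

We fix $K$ and such an $M$ for this section and the next. We regard $K$ as a
subspace of $M$, and choose an invariant unit vector $v\in M$ orthogonal to $K$.
A particle with internal space $M$ will be called a \emph{molecule}.

\medskip

We use Guichardet's model of Fock space \cite{Gu}. A \emph{configuration} in a
domain $A$ is a finite subset $\om\subset A$, with $\#\om$ points. The measure
$d\om$ gives mass $1$ to $\emptyset$ and equals $dx_1\dots dx_k/k!$ on
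$k$-point sets. It satisfies
\begin{equation}\label{sumint}
\int\sum_{\si\subset\om}f(\si,\om\setminus\si)\,d\om=\iint f(\si,\tau)\,d\si\,d\tau\,.
\end{equation}
The Fock space $F(A,K)$ consists of the square integrable functions
$\om\mapsto\psi(\om)\in K^{\ot\om}=\bigotimes_{x\in\om}K$. For disjoint $A,B$ we
have $F(A\cup B,K)=F(A,K)\ot F(B,K)$.

If $T$ is a measurable function on $A$ whose values are contractions of $K$, then
$\Gamma(T)$ multiplies $\psi(\om)$ by $\bigotimes_{x\in\om}T(x)$. Every
measurable current $g$ acts by $\pi(g)=\Gamma\bigl(K(g(\cdot))\bigr)$. If
$g_k\to g$ in measure, then $\pi(g_k)\to\pi(g)$ strongly. Motions act by moving
the configurations.

For $C\ge1$ we put
\[
|\psi|_C=\esssup_\om\,C^{-\#\om}\|\psi(\om)\|\,.
\]
Vectors with $|\psi|_1<\infty$ are dense. Currents preserve $|\cdot|_C$, and
$|\psi\ot\phi|_C\le|\psi|_C|\phi|_C$. By \eqref{sumint}, for every $h\ge0$ on $A$,
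\begin{equation}\label{intensity}
\int\sum_{x\in\om}h(x)\,\|\psi(\om)\|^2\,d\om\le C^2e^{C^2|A|}\,|\psi|_C^2\int_Ah(x)\,dx\,.
\end{equation}

\medskip

\emph{Flooding} with density $\rho>0$ adds a Poisson gas of molecules in the
state $v$. It is the operator $R:F(A,K)\to F(A,M)$ given by
\[
(R\psi)(\om)=e^{-\rho|A|/2}\sum_{\si\subset\om}\psi(\si)\ot(\sqrt\rho\,v)^{\ot(\om\setminus\si)}\,.
\]
The summands are orthogonal, since $v\perp K$. Thus
\begin{equation}\label{floodnorm}
\|(R\psi)(\om)\|^2=e^{-\rho|A|}\sum_{\si\subset\om}\rho^{\#(\om\setminus\si)}\|\psi(\si)\|^2\,.
\end{equation}
By \eqref{sumint}, $R$ is an isometry. It respects tensor products over disjoint
domains, and it intertwines all currents and all motions. Also,
\eqref{floodnorm} gives
\begin{equation}\label{floodbound}
|R\psi|_{\tilde C}\le|\psi|_C\,,\qquad\tilde C=\sqrt{C^2+\rho}\,.
\end{equation}

\medskip

\emph{Splitting} with radius $w\in(0,1/10)$ replaces a molecule by $p$ nearby
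particles. Put
\[
K'=M\oplus V_1\oplus\dots\oplus V_p\,.
\]
By \eqref{sumint}, a vector of $F(A,K')$ is a function of a \emph{colored
configuration} $(\om_0,\om_1,\dots,\om_p)$, square integrable with respect to
$d\om_0\dots d\om_p$. Its values lie in
$M^{\ot\om_0}\ot V_1^{\ot\om_1}\ot\dots\ot V_p^{\ot\om_p}$.

Let $Y$ be the set of all $y=(y_2,\dots,y_p)\in(\R^d)^{p-1}$ such that $|y_i|<w$
for all $i$ and
\begin{equation}\label{order}
|y_1-\bar y|<|y_2-\bar y|<\dots<|y_p-\bar y|\,;
\end{equation}
here $y_1=0$, and $\bar y$ is the mean of $y_1,\dots,y_p$. The set $Y$ is open and
invariant under $O(d)$. It is nonempty because, for $p\ge3$, generic points have
distinct distances to their mean. We write $|Y|$ for its volume.

A point $x\in\om$ is \emph{free} if the closed ball of radius $4w$ about $x$ lies
in $A$ and contains no other point of $\om$. Let $\om^\circ$ be the set of free
points. Given $\om$ and offsets $y(x)\in Y$ for $x\in\om^\circ$, we form the
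colored configuration
\begin{equation}\label{colored}
\om_0=\om\setminus\om^\circ\,,\qquad\om_i=\{x+y_i(x):x\in\om^\circ\}\quad(1\le i\le p)\,.
\end{equation}
It determines $\om=\om_0\cup\om_1$. It also determines the offsets, since the
balls of radius $w$ about the free points are disjoint.

The map \eqref{colored} sends $d\om\prod_xdy(x)$ to the restriction of
$d\om_0\dots d\om_p$ to its image. For the colors $0$ and $1$ this follows from
\eqref{sumint}. For $i\ge2$, note that $d\om_i$ is the product of Lebesgue
measures on the set of configurations with one point in each of given disjoint
balls.

Since $M=V_1\ot\dots\ot V_p$, the fiber over \eqref{colored} is naturally
$M^{\ot\om}$. We define $\Sigma_A:F(A,M)\to F(A,K')$ by letting $\Sigma_A\psi$
equal
\[
|Y|^{-\#\om^\circ/2}\,\psi(\om)
\]
at the colored configuration \eqref{colored}, and $0$ at colored configurations
not of this form. Then $\Sigma_A$ is an isometry. It intertwines motions and
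\emph{constant} currents.

Our basic map is the isometry
\[
J_A=\Sigma_AR:F(A,K)\to F(A,K')\,.
\]
Put $b_A(w)=|(\pd A)_{+4w}|$.

\begin{lemma}\label{estimates}
Let $A,B$ be disjoint domains of measure at most $n$, let $g:A\to G$ be
measurable, and let $C\ge1$.

(a) Put $C'=\max(\tilde C,|Y|^{-1/2})$. Then $|J_A\psi|_{C'}\le|\psi|_C$, and the
same holds for $J_A\ot J_B$ in place of $J_A$.

(b) There is a constant $N$, depending on $n,C,\rho,V_1,\dots,V_p$ but not on
$w,A,B,g$, such that
\begin{align*}
\|J_{A\cup B}\psi-(J_A\ot J_B)\psi\|^2&\le N\bigl(b_A(w)+b_B(w)\bigr)|\psi|_C^2
&&\text{on }F(A\c up B,K)\,,\\
\|\pi(g)J_A\psi-J_A\pi(g)\psi\|^2&\le N\vartheta_g(w)\,|\psi|_C^2
&&\text{on }F(A,K)\,.
\end{align*}
\end{lemma}

\begin{proof}
(a) Each split molecule brings a factor $|Y|^{-1/2}$ and at least one additional
particle. Combine this with \eqref{floodbound}.

(b) By \eqref{floodbound} and the exact properties of $R$, it is enough to prove
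the inequalities for $\Sigma$ in place of $J$, with $\tilde C$ in place of $C$.

Suppose that $\om\subset A\cup B$ avoids $(\pd A)_{+4w}\cup(\pd B)_{+4w}$. Then a
point of $\om$ is free in $A\cup B$ if and only if it is free in the part, $A$ or
$B$, that contains it. So $\Sigma_{A\cup B}$ and $\Sigma_A\ot\Sigma_B$ agree on
vectors supported by such configurations. The remaining part of $\psi$ is
estimated by \eqref{intensity}, with $h$ the indicator of the two neighborhoods.
This gives the first inequality.

Let $\lambda$ be a Lipschitz constant for $V_1,\dots,V_p$. At the configuration
\eqref{colored}, the vectors $\pi(g)\Sigma_A\psi$ and $\Sigma_A\pi(g)\psi$ are
obtained from $\Sigma_A\psi$ by two unitary operators $u,u'$. They satisfy
\[
\|u-u'\|^2\le2\|u-u'\|\le2\lambda\sum_{x\in\om^\circ}\sum_{i=2}^p
\dist\bigl(g(x+y_i(x)),g(x)\bigr)\,.
\]
The average over the offsets is at most $\sum_{x\in\om}h(x)$, for a function
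$h\ge0$ with $\int_Ah\le2\lambda p\,\vartheta_g(w)$. Apply \eqref{intensity} again.
\end{proof}

\section{Hiding a state from the commutant}

Here $A=Q$ and $J=J_Q$. We show that an operator commuting with the currents can
hardly tell one vector $J\psi$ from another. Let
$P_\rho(d\om)=e^{-\rho}\rho^{\#\om}\,d\om$ be the law of the Poisson process of
intensity $\rho$ in $Q$.

\begin{lemma}\label{LLN}
For every unit vector $\psi\in F(Q,K)$, the $L_1$ distance between the measures
$\|(R\psi)(\om)\|^2\,d\om$ and $P_\rho$ tends to $0$ as $\rho\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{floodnorm}, the density of the first measure with respect to the second
is $L_\rho h$, where $h=\|\psi(\cdot)\|^2$ and
\[
(L_\rho h)(\om)=\sum_{\si\subset\om}\rho^{-\#\si}h(\si)\,.
\]
By \eqref{sumint}, $L_\rho$ is a contraction from $L_1(d\si)$ to $L_1(P_\rho)$.
We claim that $\|L_\rho h-\int h\,d\si\|_{L_1(P_\rho)}\to0$ for every
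$h\in L_1(d\si)$. It is enough to check this on a total set of functions $h$.

Take disjoint Borel sets $A_1,\dots,A_k\subset Q$, $k\ge0$. Let $h$ be the
indicator of the set of $k$-point configurations with one point in each $A_i$.
Such functions are total. For them, $L_\rho h=\prod_i\#(\om\cap A_i)/\rho$. The
factors are independent, with means $|A_i|$ and variances $|A_i|/\rho$. So the
product tends in $L_2$ to $\prod_i|A_i|=\int h\,d\si$.
\end{proof}

Let $F^\circ\subset F(Q,K')$ consist of the vectors supported by those colored
configurations \eqref{colored} for which $\om^\circ=\om$. This subspace is
invariant under all currents.

\begin{lemma}\label{diagonal}
Every bounded operator on $F^\circ$ that commutes with all dyadic step currents
is multiplication by a scalar function of the colored configuration.
\end{lemma}

\begin{proof}
For the configurations in question, the set of positions determines the colors.
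Indeed, two particles come from the same molecule if and only if their distance
is less than $2w$. Within a molecule, the colors are fixed by \eqref{order}.

Dyadic step currents with values in a countable dense subgroup of $G$ form a
countable family. They separate any finite set of particles. So on each fiber
they are dense in the product of copies of $G$, one copy for each particle. This
product acts irreducibly on the fiber, because the $V_i$ are irreducible.

Fix a dyadic cube $c\subset Q$. No $V_i$ has a nonzero invariant vector. Hence a
vector of $F^\circ$ is fixed by all dyadic step currents that are trivial outside
$c$ if and only if it vanishes on configurations with a particle in $c$. So the
indicator of the event ``no particle in $c$'' belongs to the von Neumann algebra
of the currents. These countably many indicators separate the configurations, and
therefore generate the algebra of all scalar multiplications.

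An operator commuting with the currents is thus decomposable. Almost all of its
fibers commute with the countable family above, so they are scalars.
\end{proof}

Let $r<\de$ be powers of $1/2$. We introduce a slab $D$ and a comb $E$ inside it:
\begin{equation}\label{comb}
\begin{gathered}
D=\{x\in Q:x_1\le\de\}\,,\\
E=\{x\in D:2jr<x_1\le(2j+1)r\text{ for some }j\in\Z\}\,.
\end{gathered}
\end{equation}
We write $g_0^E$ for the current equal to $g_0$ on $E$ and to the identity
elsewhere. For $\psi\in F(Q,K)$, let $\psi^0$ be the part of $\psi$ supported by
configurations that miss $D$.

Part (a) of the next lemma will give irreducibility. Parts (b) and (c) are used
in Sect.~7.

\begin{lemma}\label{step}
Let $\cT$ be a finite set of unit vectors of $F(Q,K)$, and let $\eps>0$. Choose
$\de$ small enough, then $\rho$ large enough, then $w$ small enough, and then $r$
small enough, each threshold depending on the preceding choices. Then for all
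$\psi,\phi\in\cT$:

(a) $|\ip{ZJ\psi}{J\psi}-\ip{ZJ\phi}{J\phi}|<\eps$ for every contraction $Z$ on
$F(Q,K')$ that commutes with the step currents of mesh $r$;

(b) $|\ip{\pi(g_0^E)J\psi}{J\psi}|<\eps$;

(c) $\|\psi-\psi^0\|<\eps/2$.
\end{lemma}

\begin{proof}
Part (c) holds for small $\de$ by dominated convergence. Put
\[
T_1=\tfrac12\bigl(\One+V(g_0)\bigr)\,,\qquad q=\frac{\tr(T_1^*T_1)}{\dim V}\,.
\]
Then $q<1$, since $V(g_0)\ne\One$. Take $\rho$ so large that
$e^{-(1-q)\rho\de}<\eps^2/16$, and that the distance in Lemma \ref{LLN} is less
than $\eps/8$ for all $\psi\in\cT$. For almost every $\om$ we have
$\om^\circ=\om$ when $w$ is small. So for small $w$,
\begin{equation}\label{unsplit}
\int_{\om^\circ\ne\om}\|(R\psi)(\om)\|^2\,d\om<\Bigl(\frac\eps{16}\Bigr)^2
\quad\text{for all }\psi\in\cT\,.
\end{equation}
The left-hand side is the squared distance from $J\psi$ to $F^\circ$.

(a) Suppose first that the contraction $Z$ commutes with \emph{all} dyadic step
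currents. By Lemma \ref{diagonal}, its compression to $F^\circ$ is multiplication
by a function of $\om$ and the offsets, of modulus at most $1$. Let $z(\om)$ be the
average of this function over the offsets. By \eqref{unsplit},
\[
\Bigl|\ip{ZJ\psi}{J\psi}-\int_{\om^\circ=\om}z(\om)\,\|(R\psi)(\om)\|^2\,d\om\Bigr|<\frac\eps8\,.
\]
The integral is within $\eps/8$ of $\int_{\om^\circ=\om}z\,dP_\rho$, which does not
depend on $\psi$. Hence the difference in (a) is less than $\eps/2$.

If (a) failed for arbitrarily small $r$, it would fail for a fixed pair
$\psi,\phi$ and a sequence of contractions $Z_k$, with meshes tending to $0$. A
weak limit point of the $Z_k$ would commute with all dyadic step currents and
give a difference of at least $\eps$. This is impossible.

(b) As $r\to0$, the indicator of $E$ tends weakly to one half of the indicator of
$D$. Let $T$ equal $\frac12(\One+K'(g_0))$ on $D$ and $\One$ elsewhere. Then the
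action of $g_0^E$ on the one-particle space tends weakly to multiplication by $T$.
Hence $\pi(g_0^E)\to\Gamma(T)$ weakly. It is therefore enough to prove that
$\|\Gamma(T)J\psi\|<\eps$.

Over $D$, the vector $R\psi^0$ is a pure Poisson gas of molecules in the state
$v$, in tensor product with a vector over $Q\setminus D$. The reduced density
matrix of $v$ on $V_1=V$ commutes with $G$, so it equals $\One/\dim V$. Thus
$\|(T_1\ot\One)v\|^2=q$.

When $\om^\circ=\om$, each molecule at $x\in D$ leaves its first particle at $x$.
The operator $\Gamma(T)$ acts on this particle by $T_1$, and on the other
particles by contractions. So it multiplies the squared norm by at most
$q^{\#(\om\cap D)}$. By \eqref{floodnorm}, the bound \eqref{unsplit} holds for
$\psi^0$ as well. Therefore
\[
\|\Gamma(T)J\psi^0\|^2\le e^{-(1-q)\rho\de}+\Bigl(\frac\eps{16}\Bigr)^2<\frac{\eps^2}4\,.
\]
Together with (c), this gives $\|\Gamma(T)J\psi\|<\eps$.
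\end{proof}

\section{Constructing the continuous product}

Put $K_1=V$. Given $K_n$, choose $M_n\supset K_n\oplus\C$ by Lemma
\ref{molecule}, and let $K_{n+1}=K_n'$ as in Sect.~3. We arrange that every
nontrivial irreducible representation serves as $U$ at some stage. Write
$F_n(A)=F(A,K_n)$.

At stage $n$ we have two isometries $F_n(A)\to F_{n+1}(A)$. The \emph{active} one
is the map $J_A$ of Sect.~3, with parameters $\rho_n,w_n$ to be chosen. The
\emph{idle} one is induced by the inclusions $K_n\subset M_n\subset K_{n+1}$. It
respects tensor products, currents and motions exactly.

For each $m$, fix a sequence $\psi_{m,1},\psi_{m,2},\dots$ that is dense in the
unit sphere of $F_m(Q)$ and satisfies $|\psi_{m,j}|_1<\infty$.

We choose the parameters by induction, starting from $C_1=1$ and $r_0=1$. Let
$\cT_n\subset F_n(Q)$ consist of the images of the vectors $\psi_{m,j}$,
$m,j\le n$, under all compositions of active or idle maps of the stages
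$m,\dots,n-1$. This set is finite. Apply Lemma \ref{step} to $\cT_n$ with
$\eps=1/n$, obtaining $\de_n,\rho_n,w_n,r_n$. We take $\de_n\le1/n$, $w_n\le1/n$
and $r_n\le r_{n-1}$.

Two more demands are made on $w_n$. Call a domain $A$ \emph{$n$-good} if
$|A|\le n$ and $b_A(w_n)\le w_n^{1/(2n)}$. Call a current $g$ on $A$
\emph{$n$-good} if $|A|\le n$ and $\vartheta_g(w_n)\le w_n^{1/(2n)}$. We take
$w_n$ so small that the following hold.

(G1) For all disjoint $n$-good domains $A,B$ and all $n$-good currents $g$, the
active map of stage $n$ satisfies
\begin{align*}
\|J_{A\cup B}\psi-(J_A\ot J_B)\psi\|&\le2^{-n}|\psi|_{C_n}\,,\\
\|\pi(g)J_A\psi-J_A\pi(g)\psi\|&\le2^{-n}|\psi|_{C_n}\,.
\end{align*}

(G2) Every union of dyadic cubes of side $r_{n-1}$ in $Q$ is $n$-good, and so is
every step current of mesh $r_{n-1}$.

Condition (G1) can be met because the constant $N$ of Lemma \ref{estimates} does
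not depend on $w$. Condition (G2) can be met because $b_A(w)$ and
$\vartheta_g(w)$ are at most $\const\cdot w/r_{n-1}$ for these $A$ and $g$.

Finally, let $C_{n+1}$ be the number $C'$ of Lemma \ref{estimates}(a) for
$C=C_n$. This completes stage $n$.

Every domain and every regular current is $n$-good for all large $n$. For
currents on a given domain, the threshold depends only on the constants
$c,\kappa$.

\medskip

Now fix an infinite set $S\subset\N$. Let $J_n^A$ be the active map if $n\in S$,
and the idle map otherwise. In both cases (G1) holds, and
\begin{equation}\label{tame}
|J_n^A\psi|_{C_{n+1}}\le|\psi|_{C_n}\,,\qquad
|(J_n^A\ot J_n^B)\psi|_{C_{n+1}}\le|\psi|_{C_n}\,.
\end{equation}
We define $H_A$ as the inductive limit of the Hilbert spaces $F_n(A)$ along the
isometries $J_n^A$. The canonical isometries $I_n^A:F_n(A)\to H_A$ satisfy
$I_{n+1}^AJ_n^A=I_n^A$.

Say that a sequence $\psi_n\in F_n(A)$, defined for large $n$, \emph{represents}
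$\xi\in H_A$ if
\[
I_n^A\psi_n\to\xi\qquad\text{and}\qquad\sup_n|\psi_n|_{C_n}<\infty\,.
\]
By \eqref{tame}, the vectors that can be represented are dense in $H_A$.

\begin{lemma}\label{limit}
(a) For disjoint domains $A,B$ there is a unitary operator
$W_{A,B}:H_A\ot H_B\to H_{A\cup B}$ such that
\[
\|W_{A,B}(I_n^A\ot I_n^B)\psi-I_n^{A\cup B}\psi\|\le2^{1-n}|\psi|_{C_n}
\quad\text{for }\psi\in F_n(A\cup B)\,,
\]
whenever $A$ and $B$ are $m$-good for all $m\ge n$.

(b) For a regular current $g$ on $A$ there is an isometry $\pi(g)$ of $H_A$ such
that
\[
\|\pi(g)I_n^A\psi-I_n^A\pi(g)\psi\|\le2^{1-n}|\psi|_{C_n}
\quad\text{for }\psi\in F_n(A)\,,
\]
whenever $g$ is $m$-good for all $m\ge n$.
\end{lemma}

\begin{proof}
(a) The space $H_A\ot H_B$ is the inductive limit of the spaces $F_m(A\cup B)$
along $J_m^A\ot J_m^B$. Let $|\psi|_{C_n}<\infty$. Put $\psi_n=\psi$ and
$\psi_{m+1}=(J_m^A\ot J_m^B)\psi_m$. By (G1) and \eqref{tame},
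\[
\|I_{m+1}^{A\cup B}\psi_{m+1}-I_m^{A\cup B}\psi_m\|
=\|(J_m^A\ot J_m^B)\psi_m-J_m^{A\cup B}\psi_m\|\le2^{-m}|\psi|_{C_n}\,.
\]
So we may define $W_{A,B}(I_n^A\ot I_n^B)\psi=\lim_mI_m^{A\cup B}\psi_m$. These
definitions are consistent for different $n$. They give an isometry on a dense
subspace, satisfying the stated bound. The bound also shows that every vector of
$H_{A\cup B}$ that can be represented lies in the closure of the range. Hence the
isometry extends to a unitary operator.

(b) Put $\psi_n=\psi$ and $\psi_{m+1}=J_m^A\psi_m$. Then
\[
\|I_{m+1}^A\pi(g)\psi_{m+1}-I_m^A\pi(g)\psi_m\|
=\|\pi(g)J_m^A\psi_m-J_m^A\pi(g)\psi_m\|\le2^{-m}|\psi|_{C_n}\,.
\]
Define $\pi(g)I_n^A\psi=\lim_mI_m^A\pi(g)\psi_m$.
\end{proof}

\begin{lemma}\label{structure}
(a) The spaces $H_A$ and the operators $W_{A,B}$ form a homogeneous continuous
product.

(b) The operators $\pi(g)$ form a unitary representation of the group of regular
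currents on $A$, compatible with $W$ and with motions. The constant currents give
an action of $G$, faithful on $H_A$ whenever $|A|>0$.

(c) Let $g_k\to g$ in measure on $A$, all these currents being regular with the
same constants $c,\kappa$. Then $\pi(g_k)\to\pi(g)$ strongly.

(d) For $X=\R$, the spaces $\cE_t=H_{(0,t]}$ form a product system with an action
of $G$.
\end{lemma}

\begin{proof}
(a), (b) Motions commute with the maps $J_n$, so they act on the inductive
limits. Let $(\psi_n)$ represent $\xi\in H_A$, and let $(\phi_n)$ represent
$\eta\in H_B$. By Lemma \ref{limit}, $(\psi_n\ot\phi_n)$ represents
$W_{A,B}(\xi\ot\eta)$, and $(\pi(g)\psi_n)$ represents $\pi(g)\xi$. Also,
$(\theta^u\psi_n)$ represents $\theta^u\xi$.

Each required identity holds in the Fock spaces. It therefore holds on
represented vectors, and by density everywhere. This applies to associativity and
commutativity of $W$, to the group law for $\pi$, and to the compatibility of
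$\pi$, $W$ and $\theta$ with one another. The group law makes each $\pi(g)$
unitary.

Constant currents commute with the maps $I_n^A$ exactly. So they give a strongly
continuous representation of $G$. If $|A|>0$, it contains every $K_n$, and hence
every irreducible representation.

(c) The bound in Lemma \ref{limit}(b) holds uniformly in $k$ for all large $n$.
On each $F_n(A)$ we have strong convergence. These two facts give convergence on
represented vectors.

(d) The product of $\xi\in\cE_s$ and $\eta\in\cE_t$ is $W(\xi\ot\theta^s\eta)$,
where $\theta^s$ is the shift by $s$. It remains to provide the Borel structure.

Call a section elementary if it has the form $t\mapsto I_n^{(0,t]}\psi_t$, where
$\psi_t(\om)$ is bounded and jointly Borel in $(t,\om)$. The explicit formulas of
Sect.~3 show that the maps $J_m^{(0,t]}$ preserve joint measurability. So inner
products of elementary sections are Borel functions of $t$. Countably many such
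sections are total in every fiber. They define a measurable field with
infinite-dimensional fibers, which is therefore isomorphic to a constant field.

The product of two elementary sections, taken at $s$ and $t$, is a limit of
vectors $I_m^{(0,s+t]}(\psi_{m,s}\ot\theta^s\phi_{m,t})$. Here $\psi_{m,s}$ and
$\phi_{m,t}$ are the images of the given vectors at level $m$. These vectors
depend measurably on $(s,t)$, so multiplication is Borel. Finally, each element
of $G$ sends elementary sections to elementary sections.
\end{proof}

\section{Irreducibility}

We now work on $Q$ and omit it from the notation. The vectors $I_m\psi_{m,j}$ will
be called \emph{test vectors}. They are dense in the unit sphere of $H_Q$. By
\eqref{tame}, for each test vector $\xi$ there is a number $a$ such that, for all
large $n$,
\begin{equation}\label{test}
\xi=I_n\psi=I_{n+1}J_n\psi\quad\text{with }\psi\in\cT_n\,,\quad|\psi|_{C_n}\le a\,.
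\end{equation}
By (G2), step currents of mesh $r_n$ are $m$-good for all $m>n$. So Lemma
\ref{limit}(b) gives
\begin{equation}\label{close}
\|\pi(g)\xi-I_{n+1}\pi(g)J_n\psi\|\le2^{-n}a\quad\text{for all $g$ of mesh $r_n$.}
\end{equation}

\begin{theorem}\label{irreducible}
The dyadic step currents act irreducibly on $H_Q$. Consequently, the action of $G$
is irreducible.
\end{theorem}

\begin{proof}
Let $Z$ be a contraction on $H_Q$ commuting with all dyadic step currents. The
step currents of mesh $r_n$ form a compact group, a finite power of $G$. We
average over it, putting
\[
Z_n=\int\pi(g)^*\,I_{n+1}^*ZI_{n+1}\,\pi(g)\,dg\,.
\]
This is a contraction on $F_{n+1}(Q)$ that commutes with the step currents of
mesh $r_n$.

Let $\xi$ be a test vector, with $\psi$ as in \eqref{test}. We have
$\ip{Z\pi(g)\xi}{\pi(g)\xi}=\ip{Z\xi}\xi$ for all $g$ in the group. So
\eqref{close} gives
\[
|\ip{Z_nJ_n\psi}{J_n\psi}-\ip{Z\xi}\xi|\le2^{1-n}a\,.
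\]
Let $\xi'$ be another test vector, with constant $a'$. For large $n\in S$, Lemma
\ref{step}(a) applies to $Z_n$ and yields
\[
|\ip{Z\xi}\xi-\ip{Z\xi'}{\xi'}|\le\frac1n+2^{1-n}(a+a')\,.
\]
Since $S$ is infinite, the left-hand side vanishes. Thus $\ip{Z\xi}\xi$ is constant
on the unit sphere, and $Z$ is a scalar. The second claim follows by Remark
\ref{oneQ}.
\end{proof}

\begin{theorem}\label{smooth}
Let $G$ be a connected Lie group and $A$ a domain. The smooth currents that are
trivial outside a compact subset of the interior of $A$ act irreducibly on $H_A$.
\end{theorem}

\begin{proof}
Let $B\subset A$ be a domain, with exponent $\kappa\le1$, and let $\zeta$ belong to
the Lie algebra of $G$. The exponential map of $G$ is onto. So by Theorem
\ref{irreducible} it is enough to show that $\pi(\exp(\One_B\zeta))$ is a strong
limit of smooth currents of the stated kind.

Let $f_k$ be the convolution of the indicator of $B\setminus(\pd B)_{+2/k}$ with a
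standard mollifier of radius $1/k$. Then $f_k$ is smooth, with compact support in
the interior of $B$. It equals $\One_B$ outside $(\pd B)_{+3/k}$, and
$|\nabla f_k|\le\const\cdot k$.

Let $|y|\le w$. If $w\le1/k$, the function $|f_k(x+y)-f_k(x)|$ is at most
$\const\cdot kw$ and vanishes outside $(\pd B)_{+4/k}$. Its integral is at most
$\const\cdot k^{1-\kappa}w\le\const\cdot w^\kappa$. If $w>1/k$, it is at most $1$ and
vanishes outside $(\pd B)_{+4w}$, which gives the same bound.

Hence the currents $\exp(f_k\zeta)$ are regular with common constants. They tend
in measure to $\exp(\One_B\zeta)$. Apply Lemma \ref{structure}(c).
\end{proof}

\section{Type $III$, and an invariant}

Let $D_n$ and $E_n$ be the slab and the comb \eqref{comb} of stage $n$. They do not
depend on $S$. For a unit vector $\xi\in H_Q$, let $\Delta_n(\xi)$ be the distance
from $\xi$ to the set of product vectors of
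\[
H_Q=H_{E_n}\ot H_{Q\setminus E_n}\,.
\]
The group plays no part in this definition.

\begin{lemma}\label{invariant}
For every unit vector $\xi\in H_Q$:

(a) $\Delta_n(\xi)\to0$ as $n\to\infty$ outside $S$;

(b) $\Delta_n(\xi)$ does not tend to $0$ along any infinite subset of $S$.
\end{lemma}

\begin{proof}
(a) Each $\Delta_n$ is $1$-Lipschitz, so we may assume that $\xi$ is a test vector.
Take $\psi$ as in \eqref{test}. By Lemma \ref{step}(c), $\|\psi-\psi^0\|<1/n$. The
vector $\psi^0$ is the tensor product of the vacuum over $E_n$ and a vector over
$Q\setminus E_n$. For $n\notin S$ the map $J_n$ is idle, so $J_n\psi^0$ has the same
form.

By (G2), both $E_n$ and $Q\setminus E_n$ are $m$-good for all $m>n$. Lemma
\ref{limit}(a) shows that $I_{n+1}J_n\psi^0$ is within $2^{-n}a$ of a product
vector. Thus $\Delta_n(\xi)\le1/n+2^{-n}a$.

(b) Consider the currents $g_0^{E_n}$ and $g_0^{D_n}$. By \eqref{close} and Lemma
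\ref{step}(b),
\begin{equation}\label{tozero}
\ip{\pi(g_0^{E_n})\xi}\xi\to0\quad\text{as }n\to\infty\,,\ n\in S\,.
\end{equation}
This holds for test vectors, and hence for all $\xi$. On the other hand, the
currents $g_0^{D_n}$ satisfy $\vartheta(w)\le w$ and tend to the identity in
measure. By Lemma \ref{structure}(c),
\begin{equation}\label{toone}
\ip{\pi(g_0^{D_n})\xi}\xi\to1\,.
\end{equation}

On $H_{E_n}\ot H_{Q\setminus E_n}$ we have $\pi(g_0^{E_n})=u_n\ot\One$ and
$\pi(g_0^{D_n})=u_n\ot u_n'$, with the same unitary operator $u_n$. Suppose that
$\|\xi-\xi_n\ot\xi_n'\|\to0$ along an infinite subset of $S$, where $\xi_n,\xi_n'$
are unit vectors. Then \eqref{tozero} gives $\ip{u_n\xi_n}{\xi_n}\to0$, whereas
\eqref{toone} gives $|\ip{u_n\xi_n}{\xi_n}|\to1$. This is a contradiction.
\end{proof}

By part (b), no unit vector is a product vector for all the sets $E_n$. So the
continuous product is of type $III$.

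Let $S,S'$ be infinite sets with $S\setminus S'$ infinite. An isomorphism between
the corresponding products would preserve every $\Delta_n$. But along
$S\setminus S'$ these numbers tend to $0$ in one product and not in the other. So
the two products are non-isomorphic, even if the group and the motions are
ignored. For $X=\R$ the sets $E_n$ are finite unions of intervals, and the same
arguments apply to the product systems.

There is a continuum of infinite subsets of $\N$ with pairwise finite
intersections. Collecting Lemma \ref{structure} and Theorems \ref{irreducible} and
\ref{smooth}, we obtain the main result.

\begin{theorem}\label{main}
Let $G$ be a nontrivial compact metrizable group with trivial center, and let $X$
be $\R^d$ or the torus $\R^d/(2\Z)^d$, $d\ge1$. There is a continuum of mutually
non-isomorphic homogeneous continuous products over $X$, all of type $III$, each
with the following properties.

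(a) The group $G$ acts on the product faithfully and irreducibly.

(b) The action extends from step currents to all regular currents, covariantly
under motions.

(c) If $G$ is a connected Lie group, the smooth currents compactly supported in
the interior of a domain $A$ act irreducibly on $H_A$.

For $X=\R$ these products give a continuum of mutually non-isomorphic product
systems of type $III$, each carrying a faithful irreducible action of $G$.
\end{theorem}

The whole torus is a domain. Translations act on its Hilbert space strongly
continuously and fix the image of the vacuum, because they commute with the maps
$I_n$. For a connected Lie group $G$ we thus get irreducible representations of
$C^\infty(X,G)$ with a translation invariant vector, in which all local algebras
are factors of type $I$. For $d=1$ these are representations of the loop group.

\section{Which groups act}

The construction and the obstruction of Sect.~2 match exactly.

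\begin{theorem}\label{criterion}
Let $G$ be a second countable locally compact group with property (T). The
following conditions are equivalent.

(a) $G$ acts irreducibly on some product system.

(b) $G$ acts irreducibly on a continuum of mutually non-isomorphic product
systems.

(c) There is a continuous homomorphism with dense image from $G$ to a nontrivial
compact metrizable group with trivial center.

\noindent
Every product system on which $G$ acts irreducibly is of type $III$. If $G$ is
compact, a faithful irreducible action exists if and only if $G$ is nontrivial and
has trivial center.
\end{theorem}

\begin{proof}
Clearly (b) implies (a). Theorem \ref{necessary} shows that (a) implies (c), and
gives type $III$.

Let $G\to L$ be a homomorphism as in (c). Compose it with the actions of $L$ given
by Theorem \ref{main}. For each partition, the step currents of $G$ are strongly
dense in those of $L$. So the actions of $G$ are irreducible, and (b) holds.

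If $G$ is compact and $\pi_1$ is faithful, then the group $L$ of Theorem
\ref{necessary} is isomorphic to $G$. This proves the necessity in the last claim.
Sufficiency is Theorem \ref{main}.
\end{proof}

A finite group satisfies (c) if and only if it is not nilpotent. A compact
connected Lie group satisfies (c) if and only if it is not abelian. The group
$SL_3(\Z)$ satisfies (c), since it maps onto the simple group $SL_3(\Z/2\Z)$. For
all these groups an irreducible continuous product of representations exists, and
it can live only on a product system of type $III$. A noncompact connected simple
Lie group with property (T), such as $SL_3(\R)$, has no nontrivial
finite-dimensional unitary representation. It therefore acts irreducibly on no
product system of any type.

\end{document}
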